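# Fourier Coefficients of Eisenstein Series and the Unfolding of Global Integrals

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every reductive group over a number field, we prove that the maximal orbits supporting Fourier coefficients of a convergent Eisenstein series are induced from those of the inducing representation, as conjectured by Ginzburg. We then disprove the conjecture of Ginzburg and Hundley that only the open orbit contributes to an integral of open orbit type. For the integrals on $F_4$ without a theta function we determine exactly when it holds. One of the exceptions is a nonzero Eulerian integral for $G_2\times GL_3$.

## 1. Introduction

Many integral representations of automorphic $L$-functions begin with a Fourier coefficient of an Eisenstein series. To design such an integral one must know which coefficients the series supports. To unfold it one must know which double cosets contribute. Ginzburg and Hundley [GH] proposed a general answer to each question. We prove the first and disprove the second.

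Let $H$ be a reductive group and $\mathcal O$ a nilpotent orbit. The orbit gives a unipotent group $U$, a reductive stabilizer $C$, and a theta function $\theta$, which is a character of $U$ if $\mathcal O$ is even. Let $E$ be an Eisenstein series induced from a representation $\tau$ of the Levi part of $P=MU_P$, and let $\pi$ be a generic cuspidal representation of $C$. The integrals of [GH] are
$$I=\int_{C(F)\backslash C(\mathbb A)}\int_{U(F)\backslash U(\mathbb A)}\varphi_\pi(c)\,\theta(uc)\,E(uc,s)\,du\,dc. \tag{1}$$
One assumes that $\tau$ is attached to a single orbit $\mathcal O_\tau$, and imposes the basic equation
$$\tfrac12\dim\mathcal O_\tau+\dim U_P=\tfrac12\dim\mathcal O+\dim B_C, \tag{2}$$
where $B_C$ is a Borel subgroup of $C$.

Behind (2) lies the expectation, from [G, §5] and [GH, §4], that $E$ is attached to the orbit induced from $\mathcal O_\tau$. In [GH] the resulting dimension formula is announced for groups of low rank. On $GL_n$, Cai [Cai] treated degenerate Eisenstein series (see also [Z]), and Liu and Xu [LX] treated isobaric sums. Hou and Lei [HL] recently studied degenerate series on symplectic groups. The $p$-adic analogue goes back to [MW]. Theorem 4 proves the statement for all $H$, $P$ and $\tau$, with no local hypothesis, and also determines the rational forms of the orbit. Its main inputs are the work of Gomez, Gourevitch and Sahi [GGS1, GGS2], which was also used for $GL_n$, and that of Lusztig and Spaltenstein [LS].

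Unfolding (1) gives a sum over $P(F)\backslash H(F)/C(F)U(F)$. The integral is of *open orbit type* if there is an open double coset whose rational points give exactly one term. The conjecture in [GH, §5.1], which we call the *open orbit conjecture*, says that all other terms then vanish. We prove three things about it.

- It is false in each of $F_4,E_6,E_7,E_8$ (Corollary 7).
- For the even orbits of $F_4$ it holds with exactly three exceptions (Theorem 8). Two of them are Eulerian integrals, for $G_2\times GL_3$ and $PGL_2\times GL_3$, carried entirely by a non-open orbit.
- In its version with theta functions, it remains false even if the open term is assumed to be nonzero (Theorem 9).

Section 2 fixes notation, and Section 3 treats Eisenstein series. Section 4 describes the unfolding of (1) in general. Sections 5 and 6 concern $F_4$. We do not identify the $L$-functions of the two Eulerian integrals, and we do not classify all exceptions involving a theta function.

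## 2. Basic notations

Let $F$ be a number field, $\psi$ a nontrivial character of $F\backslash\mathbb A$, and $[G]=G(F)\backslash G(\mathbb A)$. Let $H$ be a connected reductive $F$-group, with a nondegenerate invariant symmetric form $\kappa$ on $\mathfrak h$. Nilpotent orbits are taken over $\overline F$ and ordered by closure. We write $\mathcal O_f$ for the orbit of $f$ and $\mathfrak z(f)$ for its centralizer.

Suppose that $S\in\mathfrak h(F)$ and that $\operatorname{ad}S$ is diagonalizable with rational eigenvalues. Write $\mathfrak h^S_j$, $\mathfrak h^S_{>j}$, etc. for the sums of eigenspaces. For $y\in\mathfrak h^S_{\ge-2}(F)$ and a smooth function $\varphi$ on $[H]$, put
$$\varphi^{S,y}(g)=\int_{[\exp\mathfrak h^S_{>1}]}\varphi(vg)\psi_y(v)^{-1}dv,\qquad \psi_y(\exp X)=\psi(\kappa(y,X)).$$
We call $(S,f)$ a *Whittaker pair* if $[S,f]=-2f$. A nilpotent $f\in\mathfrak h(F)$ *occurs* in $\varphi$ if $\varphi^{h,f}\ne0$, where $(e,h,f)$ is an $\mathfrak{sl}_2$-triple over $F$. An orbit occurs if one of its rational points does. As in [GH], $\mathcal O_H(\sigma)$ is the set of maximal orbits occurring in a representation $\sigma$. Given the triple, we put
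$$\mathfrak h_j=\mathfrak h^h_j,\qquad U=\exp\mathfrak h_{\ge1},\qquad V=\exp\mathfrak h_{\ge2},\qquad M_{\mathcal O}=Z_H(h),\qquad C=Z_H(e,h,f)^0.$$

Let $P=MU_P$ be a parabolic $F$-subgroup and $\mathcal O'$ a nilpotent orbit of $M$. The induced orbit $\operatorname{Ind}\mathcal O'$ meets $\mathcal O'+\mathfrak u_P$ in a dense open set. This set is a single $P$-orbit, its elements $f$ satisfy $\mathfrak z(f)\subset\mathfrak p$, and $\dim\operatorname{Ind}\mathcal O'=\dim\mathcal O'+2\dim U_P$. See [LS] or [CM, §7.1].

Let $\tau$ be an automorphic representation of $M(\mathbb A)$, realized in automorphic forms. Let $\Phi$ be a section of the representation induced from its twist by $s\in X^*(M)\otimes\mathbb C$. For maximal $P$ the twist is written $\delta_P^s$. We use smooth vectors; by continuity, the vanishing of our integrals may equally be tested on $K$-finite ones.

Let $\mathcal P$ be the variety of conjugates of $P$. For $Q=P^\gamma=\gamma^{-1}P\gamma$ with $\gamma\in H(F)$, put $\Phi_Q(g)=\Phi(\gamma g)$, and use $\gamma$ to identify $Q/U_Q$ with $M$. Then
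$$E(g,s)=\sum_{Q\in\mathcal P(F)}\Phi_Q(g).$$
We always take $\operatorname{Re}s$ far in the positive cone. Then $\sum|\Phi_Q|$ converges and has moderate growth. The space of these series is denoted $\mathcal E(\tau,s)$.

## 3. Fourier coefficients of Eisenstein series

### 3.1. A lemma on Whittaker pairs

The following lemma is due to Gomez, Gourevitch and Sahi [GGS1, GGS2]; see also [GGKPS]. Our unipotent groups differ slightly from theirs, so we include their argument.

**Lemma 1.** *Let $(S,f)$ be a Whittaker pair.*

*(a) If $\varphi^{S,f}\ne0$, then $f$ occurs in $\varphi$.*

*(b) If $f$ occurs in $\varphi$ and no orbit greater than $\mathcal O_f$ does, then $\varphi^{S,f}\neq0$.*

*Proof.* Choose the triple so that $z=S-h$ commutes with it. For rational $t\ge0$ put $S_t=h+tz$ and $\mathfrak n_t=\mathfrak h^{S_t}_{>1}$. This algebra jumps at finitely many $t$, and for small $\epsilon>0$,
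$$\mathfrak n_{t\pm\epsilon}=\mathfrak n_t\oplus(\mathfrak h^{S_t}_1\cap\mathfrak h^{\pm z}_{>0}).$$
For $y\in\mathfrak h^{S_t}_{>-2}(F)$ and either sign, we claim that
$$\varphi^{S_t,f+y}\ne0\iff\varphi^{S_{t\pm\epsilon},f+y+y'}\ne0\ \text{ for some rational }y'\in\mathfrak z(e)\cap\mathfrak h^{S_t}_{-1}\cap\mathfrak h^{\pm z}_{<0}. \tag{3}$$
Without the condition $y'\in\mathfrak z(e)$, this is Fourier expansion along $\mathfrak n_{t\pm\epsilon}/\mathfrak n_t$. Using $\mathfrak h=[f,\mathfrak h]\oplus\mathfrak z(e)$, write $y'=[f,Y]+y''$ with $Y\in\mathfrak h_1^{S_t}(F)$. Then $\exp Y$ normalizes $\mathfrak n_{t\pm\epsilon}$. It moves $f+y+y'$ to $f+y+y''$, modulo terms of $S_t$-weight $>-1$, which do not affect the character. This proves (3).

Since $h$ has nonnegative weights on $\mathfrak z(e)$, the minus sign in (3) forces $y'=0$. So $\varphi^{S_t,f}$ stays nonzero as $t$ decreases from $1$ to $0$. This proves (a).

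Next suppose that $\varphi^{S,f+y}\ne0$ with $y\in\mathfrak h^S_{>-2}(F)$. We show that an orbit $\ge\mathcal O_f$ occurs, and that an orbit $>\mathcal O_f$ occurs if $0\neq y\in\mathfrak z(e)\cap\mathfrak h^S_{<-1}$. We use descending induction on $\dim\mathcal O_f$.

Conjugating by $\exp\mathfrak h^S_{>0}(F)$, one weight at a time, we may assume $y\in\mathfrak z(e)$. We may also discard its components of weight $\ge-1$. If now $y=0$, use (a). Otherwise $y\in\mathfrak h^z_{<0}$, so its $S_t$-weights decrease as $t$ increases. Increase $t$ from $1$, applying (3) at each jump. The new terms $y'$ have weight $-1$ when they are added, so they cancel no old ones. At some $t$ the lowest weight reaches $-2$. Then
$$\varphi^{S_t,f_1+y_1}\ne0,\qquad f\ne f_1\in(f+\mathfrak z(e))\cap\mathfrak h^{S_t}_{-2},\qquad y_1\in\mathfrak h^{S_t}_{>-2}.$$
The nilpotent element $f_1$ lies in the Slodowy slice at $f$, so $\mathcal O_{f_1}>\mathcal O_f$. The induction hypothesis applies.

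Under the hypothesis of (b), it follows that only $y'=0$ can appear in (3) when $y=0$. Hence $\varphi^{S_t,f}$ stays nonzero as $t$ increases from $0$ to $1$. ∎

### 3.2. Separating the terms

Let $J\subset H$ be a unimodular $F$-subgroup, and let $\Xi$ be a continuous, rapidly decreasing function on $[J]$. Put $J_Q=J\cap Q$. Then $\int_{[J]}\Xi E=\sum_Q I_Q$, where $Q$ runs over $\mathcal P(F)/J(F)$ and
$$I_Q=\int_{J_Q(\mathbb A)\backslash J(\mathbb A)}\Pi_Q(j)\,dj,\qquad \Pi_Q(j)=\int_{[J_Q]}\Xi(lj)\Phi_Q(lj)\,dl. \tag{4}$$
Here $dl$ is a left Haar measure. We call $\Pi_Q$ the *inner period*.

**Lemma 2.** *Suppose that, for some section, $\Pi_Q$ is nonzero on a set of positive measure. Then $I_Q\neq0$ for some section. If moreover the rational points of the $J$-orbit of $Q$ form one $J(F)$-orbit, then $\int_{[J]}\Xi E\ne0$ for some section.*

*Proof.* Let $\mu_Q$ be the image of the finite complex measure $\Pi_Q(j)dj$ under the continuous injection $J_Q(\mathbb A)\backslash J(\mathbb A)\to\mathcal P(\mathbb A)$. It is nonzero. If $a$ is a smooth function on the compact space $\mathcal P(\mathbb A)$, then $g\mapsto a(P^g)\Phi(g)$ is again a section. For this section $I_Q=\int a\,d\mu_Q$. Smooth functions are uniformly dense in the continuous ones, which gives the first assertion.

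The sum $\sum_{Q'}\mu_{Q'}$ converges in total variation. Consider the Borel set of points whose component at a fixed place lies in the geometric $J$-orbit of $Q$. It carries $\mu_Q$, and under the second hypothesis it is null for every other $\mu_{Q'}$. So the sum is nonzero, and we conclude as before. ∎

Let $\mathcal P^h=\{Q\in\mathcal P:h\in\mathfrak q\}$. For $X\in\mathfrak q$, write $X_Q$ for its image in $\mathfrak m$.

**Lemma 3.** *Each $U(F)$-orbit in $\mathcal P(F)$ contains exactly one $Q\in\mathcal P^h(F)$. For this $Q$, the function*
$$\Psi_Q(g)=\int_{[V\cap Q]}\Phi_Q(vg)\psi_f(v)^{-1}dv$$
*vanishes unless $f\in\mathfrak q$. If $f\in\mathfrak q$, then $(h_Q,f_Q)$ is a Whittaker pair for $M$, and $\Psi_Q(g)=\varphi^{h_Q,f_Q}(1)$, where $\varphi(m)=\Phi_Q(mg)$.*

*Proof.* Any parabolic $F$-subgroup shares a maximal split torus with $M_{\mathcal O}U$. An element of $U(F)$ conjugates this torus into $M_{\mathcal O}$, and it then contains the cocharacter defined by $h$. This gives existence. That cocharacter contracts the whole $U$-orbit to $Q$, which gives uniqueness.

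Now $\mathfrak q$ and $\mathfrak u_Q$ are graded by $h$. The integral over $[V\cap U_Q]$ vanishes unless $f$ is orthogonal to $\mathfrak u_Q\cap\mathfrak h_2$, that is, unless $f\in\mathfrak u_Q^\perp=\mathfrak q$. Finally, the image of $V\cap Q$ in $M$ is $\exp\mathfrak m^{h_Q}_{>1}$. ∎

### 3.3. The orbits of an Eisenstein series

**Theorem 4.** *Let $H$, $P$ and $\tau$ be arbitrary, and let $\operatorname{Re}s$ be large.*

*(i) A nilpotent $f\in\mathfrak h(F)$ occurs in $\mathcal E(\tau,s)$ if and only if there is $Q\in\mathcal P(F)$ with $h,f\in\mathfrak q$ such that $\varphi^{h_Q,f_Q}\ne0$ for some $\varphi\in\tau$.*

*(ii) The set $\mathcal O_H(\mathcal E(\tau,s))$ consists of the maximal elements of $\{\operatorname{Ind}\mathcal O':\mathcal O'\in\mathcal O_M(\tau)\}$.*

*(iii) If $\mathcal O_M(\tau)=\{\mathcal O_\tau\}$, then $\mathcal O_H(\mathcal E(\tau,s))=\{\operatorname{Ind}\mathcal O_\tau\}$. A rational point of this orbit occurs if and only if it is $H(F)$-conjugate into $f_M+\mathfrak u_P$ for some $f_M\in\mathcal O_\tau(F)$ occurring in $\tau$.*

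*Proof.* Apply (4) with $J=V$ and $\Xi=\psi_f^{-1}$. The group $U$ normalizes $V$ and fixes $\psi_f$. Hence, for $Q\in\mathcal P^h(F)$ and $u\in U(F)$, the inner period at $Q^u$ is $\psi_f(j)^{-1}\Psi_Q(uj)$. Also $H^1(F,V\cap Q)=1$, so the last hypothesis of Lemma 2 holds. Thus (i) follows from Lemmas 2 and 3.

Suppose that $f$ occurs. By (i) and Lemma 1(a), $f_Q$ occurs in $\tau$ for some $Q$. So $f$ is conjugate into $\overline{\mathcal O'}+\mathfrak u_P$ for some $\mathcal O'\in\mathcal O_M(\tau)$. Therefore $\mathcal O_f\le\operatorname{Ind}\mathcal O'$, and equality forces $f_Q\in\mathcal O'$ by the dimension formula.

Conversely, let $\mathcal O'\in\mathcal O_M(\tau)$, and let $f_M\in\mathcal O'(F)$ occur in $\tau$. The induced orbit meets the affine space $f_M+\mathfrak u_P$ in a nonempty open set. Let $f$ be any rational point of this set, and complete it to a triple. The $P$-orbit of $f$ is open in the cone $\mathcal O'+\mathfrak u_P$, so $[h',f]=-2f$ for some $h'\in\mathfrak p$. Then $h-h'\in\mathfrak z(f)\subset\mathfrak p$, and hence $h\in\mathfrak p$. By Lemma 1(b), the coefficient attached to $(h_P,f_M)$ is nonzero on $\tau$. So $f$ occurs, by (i). This proves (ii) and (iii). ∎

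**Remark.** By meromorphic continuation [BL], the upper bound holds for all Laurent coefficients at every $s$, and (ii) holds outside a proper analytic subset.

## 4. Unfolding global integrals

### 4.1. The general process

From now on $H$ is split and simple, $P$ is maximal, and $C$ is semisimple and quasi-split. We take $\tau$ irreducible with $\mathcal O_M(\tau)=\{\mathcal O_\tau\}$, and we assume (2). In (1), $\theta$ is a theta function for the symplectic space $\mathfrak h_1$, with form $\langle X,Y\rangle=\kappa(f,[X,Y])$. It transforms under $V(\mathbb A)$ by $\psi_f^{-1}$. An integral is said to vanish if it is zero for all choices of data.

Apply (4) with $J=CU$ and $\Xi=\varphi_\pi\theta$. The terms $I_Q$ are the integrals $I_{w,\nu}$ of [GH]. By Lemma 3 they are indexed by $\mathcal P^h(F)/C(F)$, and $J_Q=L(U\cap Q)$ with $L=C\cap Q$. The *main component* of $\mathcal P^h$ is the one in the open $M_{\mathcal O}U$-orbit. Open orbit type means that $C$ has an open orbit on the main component, whose rational points form one $C(F)$-orbit.

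Lemmas 1(a) and 3 give a first vanishing criterion.

**(V1)** $I_Q$ vanishes unless $f\in\mathfrak q$ and $f_Q\in\overline{\mathcal O_\tau}$.

For the rest of this section let $\mathcal O$ be even, so that $U=V$. With a suitable modulus character $\delta$, we have
$$\Pi_Q(uc)=\psi_f(u)^{-1}\int_{[L]}\varphi_\pi(lc)\Psi_Q(luc)\delta(l)\,dl. \tag{5}$$
Cuspidality gives a second criterion.

**(V2)** Let $N$ be the unipotent radical of a proper parabolic $F$-subgroup of $C$. If $N$ is a normal subgroup of $L$ and $\Psi_Q$ is left $N(\mathbb A)$-invariant, then $I_Q$ vanishes. The invariance is automatic if $N\subset U_Q$.

Let $R\subset G_2$ be the stabilizer of an isotropic line in the seven-dimensional representation. In the next lemma $(C,L)$ is either $(PGL_2,B_C)$ or $(G_2,R)$. Put $N^0=1$ in the first case and $N^0=[U_R,U_R]$ in the second. Let $N_C\subset L$ be a maximal unipotent subgroup, $\psi_C$ a generic character of $[N_C]$, and $W_\pi$ the corresponding Whittaker function of $\varphi_\pi$.

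**Lemma 5.** *Suppose that $f\in\mathfrak q$, that $N_C\cap U_Q=N^0$, and that $N_C(U\cap Q)$ maps onto a maximal unipotent subgroup $N_M$ of $M$. Let $\chi$ be the character of $[N_M]$ defined by $\psi_C^{-1}\psi_f$, and put $W_\Phi(g)=\int_{[N_M]}\Phi_Q(ng)\chi(n)^{-1}dn$. Then*
$$I_Q=\int_{J_Q(\mathbb A)\backslash J(\mathbb A)}\psi_f(u)^{-1}\int_{N_C(\mathbb A)\backslash L(\mathbb A)}W_\pi(lc)W_\Phi(luc)\delta(l)\,dl\,d(uc). \tag{6}$$
*This term vanishes if and only if the $(N_M,\chi)$-coefficient vanishes on $\tau$.*

*Proof.* The group $L/N^0$ is the mirabolic subgroup of $GL_2$ or $GL_3$. Since $\Psi_Q$ is $N^0(\mathbb A)$-invariant, we may replace $\varphi_\pi$ in (5) by its average over $[N^0]$. This average is cuspidal on the mirabolic group, because its constant terms are constant terms of $\varphi_\pi$. By the expansion of Piatetski-Shapiro and Shalika it equals $\sum_{\gamma\in N_C(F)\backslash L(F)}W_\pi(\gamma lc)$. Collapsing the sum gives (6).

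To justify this, note that $\delta_Q$ restricts on $L(\mathbb A)$ to a positive power of $|\det|$, since the anticanonical bundle of $\mathcal P$ is ample on $L\backslash C$. The usual gauge estimates for Whittaker functions [JPSS] therefore give absolute convergence for $\operatorname{Re}s$ large, locally uniformly in $uc$.

Suppose that the $\chi$-coefficient is nonzero, and choose data with $W_\pi(1)W_\Phi(1)\ne0$. Distribute the power of $|\det|$ between the two factors. The same estimates then express the inner integral at $uc=1$ as an inner product of two nonzero vectors in the unitary representation of the mirabolic group induced from $\psi_C$. That representation is irreducible, by Mackey theory. So the inner integral is nonzero for some $L(\mathbb A)$-translate of $\varphi_\pi$. Now apply Lemma 2. The converse is clear. ∎

The centralizer of $h_Q$ in $M$ is the Levi quotient of $Q\cap M_{\mathcal O}$. Thus the hypothesis on $N_M$ holds whenever $N_C$ maps onto a maximal unipotent subgroup of this quotient. Note also that the $(N_M,\chi)$-coefficient comes from a Whittaker pair, so Lemma 1(a) applies to it.

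### 4.2. A special case

Let $\mathcal O$ be distinguished, so that it is even and $C=1$. Let $P^-_{\mathcal O}$ be the parabolic subgroup with Lie algebra $\mathfrak h_{\le0}$. The integral is of open orbit type exactly when the main component is a point $Q_0$, that is, when some $Q_0\in\mathcal P$ contains $P^-_{\mathcal O}$. Assume this, and let $\mathcal O_0$ be the orbit of $f_{Q_0}$.

**Proposition 6.** *The open orbit conjecture fails for some $f\in\mathcal O(F)$ if and only if $\operatorname{Ind}\mathcal O_\tau=\mathcal O$ and $\mathcal O_\tau\ne\mathcal O_0$. In that case the open term vanishes.*

*Proof.* The $P_{\mathcal O}^-$-orbit of $f$ is dense in $\mathfrak h_{<0}$. Hence $\overline{\mathcal O_0}$ is the union of the $M$-conjugates of the image of $\mathfrak h_{<0}$, and $\operatorname{Ind}\mathcal O_0=\mathcal O$. By (2), $\dim\mathcal O_\tau=\dim\mathcal O_0$. If $\operatorname{Ind}\mathcal O_\tau\ne\mathcal O$, all terms therefore vanish by (V1).

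Suppose that $\mathcal O_\tau=\mathcal O_0$ and $I_Q\neq 0$. By (V1), $f$ lies in the nilradical of a conjugate of $P_{\mathcal O}^-$ contained in $Q$. This conjugate is $P_{\mathcal O}^-$ itself, because $\mathcal O\cap\mathfrak h_{<0}$ is one $P_{\mathcal O}^-$-orbit and $Z_H(f)\subset P_{\mathcal O}^-$. Hence $Q=Q_0$.

In the remaining case $I_{Q_0}$ vanishes by (V1), while $I\ne0$ for some $f$ by Theorem 4. ∎

**Corollary 7.** *The open orbit conjecture is false for $F_4$, $E_6$, $E_7$ and $E_8$.*

*Proof.* We number the simple roots and the parabolic subgroups $P_i$ as in [GH]. Let $\mathcal O$ be subregular. Its diagram has a single zero, at $\alpha_3$ in $F_4$ and at $\alpha_4$ in $E_n$. Let $Q_0$ be opposite to $P_2$ in $F_4$ and to $P_3$ in $E_n$. Then $M$ has type $A_1\times A_k$, and $\mathcal O_0$ is nonzero on the factor $A_1$.

Let $\tau$ come from a cuspidal representation of $PGL_{k+1}$. Then $\mathcal O_\tau\ne\mathcal O_0$, and $\mathcal O_\tau$ has codimension two in the nilpotent cone. So does $\operatorname{Ind}\mathcal O_\tau$, which is therefore $\mathcal O$. ∎

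## 5. The even orbits of $F_4$

The Levi parts of $P_2$ and $P_3$ have type $A_1\times A_2$. Let $\mathcal O_*$ be the orbit which is zero on $A_1$ and regular on $A_2$. If $\mathcal O_\tau=\mathcal O_*$, then $\tau$ is trivial on $SL_2(\mathbb A)$, and it is a generic representation of $M/SL_2\cong GL_3$.

**Theorem 8.** *Let $H=F_4$, let $\mathcal O\ne0$ be even, and let (1) be of open orbit type. The open orbit conjecture holds unless $\mathcal O_\tau=\mathcal O_*$ and*
$$(\mathcal O,P)=(\widetilde A_2,P_3),\qquad(B_3,P_2),\qquad\text{or}\qquad(F_4(a_1),P_2).$$
*These three integrals are of open orbit type, and their open terms vanish. The third is nonzero for a suitable $f$. The first two are nonzero for every $\pi$ and $\tau$, and they equal the Eulerian integral (6), with $C=G_2$ and $C=PGL_2$ respectively.*

The first exception corrects an assertion of [GH, §7.3], which is valid only for the other admissible $\mathcal O_\tau$. In the notation used there, the surviving term is $I_{w_0,e}$.

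The proof occupies this section. Integral (6) is Eulerian by uniqueness of Whittaker models. We take the orbits $\mathcal O_\tau$ allowed by (2) from the table in [GH, §4]. Use the coordinates
$$\alpha_1=\epsilon_2-\epsilon_3,\quad\alpha_2=\epsilon_3-\epsilon_4,\quad\alpha_3=\epsilon_4,\quad\alpha_4=\tfrac12(\epsilon_1-\epsilon_2-\epsilon_3-\epsilon_4).$$
Let $Q_x$ be the parabolic subgroup whose roots satisfy $\alpha(x)\le0$. The conjugates of $P_i$ containing the torus are the $Q_x$ with $x$ a signed permutation of the following vectors:
$$P_1:(1,1,0,0);\quad P_2:(2,1,1,0);\quad P_3:(3,1,1,1),(2,2,2,0);\quad P_4:(2,0,0,0),(1,1,1,1).$$

Take $h$ dominant. After conjugating the pair $(Q,f)$ by $M_{\mathcal O}(F)$, we may assume that $Q=Q_x$ with $x$ dominant for $M_{\mathcal O}$. The main component corresponds to $x$ dominant for $H$. Regard $f$ as a linear form in general position on $\mathfrak h_2$. Then $f\in\mathfrak q$ means that $f$ kills the negative $x$-weights, and $f_Q$ is its restriction to weight zero.

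### 5.1. The distinguished orbits

Their diagrams are $0200$, $0202$, $2202$ and $2222$. The pair $(\mathcal O,P_i)$ is of open orbit type exactly when $\alpha_i$ has label $2$. For each such pair except $(F_4(a_1),P_2)$, only one orbit of $M$ has the required dimension, so $\mathcal O_\tau=\mathcal O_0$. For that pair the choices are $\mathcal O_0$ and $\mathcal O_*$. Proposition 6 and the proof of Corollary 7 settle all these cases.

### 5.2. The orbit $\widetilde A_2$

Here $h=(4,0,0,0)$, $M_{\mathcal O}=GSpin_7$ and $C=G_2$. The space $\mathfrak h_2$ is the spin representation, with $x$-weights $\frac12(x_1\pm x_2\pm x_3\pm x_4)$. Identify it with the split octonions $\mathbb O$ so that $f$ is the trace. Then $Q\cap M_{\mathcal O}$ is the stabilizer of an isotropic flag in the trace zero space $\mathbb O_0$.

Null lines $\ell\subset\mathbb O$ correspond to isotropic three-spaces $\ell'=\{w\in\mathbb O_0:w\ell=0\}$. Call $\ell'$ *special* if $f(\ell)=0$. Its stabilizer in $G_2$ is then $R$. Call an isotropic plane *special* if the product vanishes on it, or equivalently if every isotropic three-space containing it is special. Its stabilizer is the other maximal parabolic subgroup. The group $G_2$ is transitive on isotropic lines, on nonspecial planes and on nonspecial three-spaces. In the last case the stabilizer is $SL_3$, so there is one rational orbit. Thus $(\widetilde A_2,P_3)$ is of open orbit type.

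The form $f$ cannot kill a maximal isotropic subspace of $\mathbb O$. This excludes all $x$ with $x_1<0$, as well as $(0,2,2,2)$ and $(0,2,0,0)$. The non-open orbits with $f\in\mathfrak q$ are therefore the following. The rows with no negative weights are the closed orbits in main components.

| $P$ | $x$ | Number of negative weights | Flag |
|---|---|---|---|
| $P_1$ | $(0,1,1,0)$ | 2 | special plane |
| $P_2$ | $(2,1,1,0)$ | 0 | special plane |
| $P_2$ | $(1,2,1,0)$ | 2 | line in a special plane |
| $P_2$ | $(0,2,1,1)$ | 3 | $\ell\subset\ell'$ |
| $P_3$ | $(2,2,2,0)$ | 2 | special plane |
| $P_3$ | $(1,3,1,1)$ | 3 | $\ell\subset\ell'$ |
| $P_3$ | $(3,1,1,1)$ | 0 | special three-space |
| $P_4$ | $(1,1,1,1)$ | 1 | special three-space |

Indeed, one negative weight is the null line of the three-space, and two span the null lines of all three-spaces containing the plane. With three negative weights, every plane between the line $\ell$ and the three-space must be special, so the three-space is $\ell'$.

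In the first six rows, let $N$ be the unipotent radical of the stabilizer in $G_2$ of the special plane, or of $\ell$. It acts trivially on the successive quotients of the flag and its orthogonal flag. So $N\subset U_Q$, and (V2) applies.

In the last two rows $L=R$, and $N_C$ maps onto a maximal unipotent subgroup of $GL(\ell')$ with kernel $N^0$. So Lemma 5 applies.

For $P_4$, the four weights $\le0$ span a maximal isotropic subspace, so $f_Q\ne0$. Thus $\chi$ is nontrivial on three root groups, and it is generic. Since $\mathcal O_\tau=(51^2)$, the term vanishes.

For $P_3$ and $x=(3,1,1,1)$, the only root of weight zero is $\alpha_4$, the root of the factor $A_1$. On the open orbit $f_Q\ne0$, so the open term vanishes if $\mathcal O_\tau=\mathcal O_*$. On the closed orbit $f_Q=0$, so $\chi$ is generic on $A_2$ and trivial on $A_1$. Among the admissible orbits, this term is therefore nonzero exactly for $\mathcal O_\tau=\mathcal O_*$.

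### 5.3. The orbit $B_3$

Here $h=(6,4,2,0)$, the derived group of $M_{\mathcal O}$ is $SL_3$, and $\mathfrak h_2=F\oplus\operatorname{Sym}^2F^3$. The form $f$ consists of a nonzero scalar and a nondegenerate quadratic form $q$, and $C=SO(q)\cong PGL_2$.

For $P_3$ and $P_4$ the main component is a projective plane. The square classes of the values of $q$, or of its dual, separate infinitely many rational orbits in the open orbit. These integrals are not of open orbit type.

The $x$-weights on $\mathfrak h_2$ are $a=x_2-x_3$ and $\frac12(b_i+b_j)$, where
$$b_1=x_3-x_4\ \le\ b_2=x_3+x_4\ \le\ b_3=x_1-x_2.$$
If $f\in\mathfrak q$, nondegeneracy forces $a\ge0$, $b_2\ge0$ and $b_1+b_3\ge0$. For $P_1$ and $P_2$ the main component is a point, and there are three other solutions.

| $P$ | $x$ | $a$ | $(b_1,b_2,b_3)$ |
|---|---|---|---|
| $P_1$ | $(1,0,0,1)$ | 0 | $(-1,1,1)$ |
| $P_2$ | $(2,1,0,1)$ | 1 | $(-1,1,1)$ |
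| $P_2$ | $(2,0,-1,1)$ | 1 | $(-2,0,2)$ |

In each row $Q$ is determined by a point of the conic $q=0$. So there is one rational orbit, with $L=B_C$. In the last row $Q\cap SL_3$ is a Borel subgroup, hence $N_C\subset U_Q$ and (V2) applies.

In the first two rows Lemma 5 applies, since $N_C$ contains regular unipotent elements of $SL_3$. The character $\chi$ is nontrivial on two short root groups, one coming from $N_C$ and one from $q$. For $P_1$ it is also nontrivial on the root group of $\alpha_1$, because $a=0$. So it is generic, and the term vanishes since $\mathcal O_\tau=(42)$.

For $P_2$, the character is generic on $A_2$ and trivial on $A_1$. The term is nonzero exactly for $\mathcal O_\tau=\mathcal O_*$. In that case the open term vanishes by (V1), because $a=0$ at $x=(2,1,1,0)$.

### 5.4. The orbit $A_2$

Here $h=(2,2,0,0)$ and $M_{\mathcal O}=GSp(D)$ with $\dim D=6$. The space $\mathfrak h_2\subset\wedge^3D$ is spanned by the lines $\wedge^3\Lambda$ with $\Lambda$ Lagrangian. Over $\overline F$ there is a polarization $D=D'\oplus D''$ with $f=\det_{D'}+\det_{D''}$ and $C=SL(D')$. Over $F$, the group $C$ is the special unitary group of a hermitian structure on $D$, relative to a quadratic étale algebra. See [I, §5].

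For $P_4,P_3,P_2$ the main component consists of the isotropic $k$-spaces of $D$, with $k=1,2,3$. Restrict the quadratic form of the hermitian structure to such a space. The square class of its discriminant is $C(F)$-invariant. If $w_1,w_2,w_3$ is an orthogonal hermitian basis, the discriminant on the span of $\lambda w_1,w_2,\dots,w_k$ varies with the norm of $\lambda$. By weak approximation the invariant is nonconstant on every nonempty open set. So these integrals are not of open orbit type.

Let $P=P_1$, so that $\mathcal O_\tau=(2^21^2)$. Then $Q$ is the stabilizer of the line of a long root element $X$, and $f\in\mathfrak q$ means $[f,X]=0$. So $X$ has $h$-weight $-4$, $-2$ or $0$. Weight $-4$ gives the open orbit. Weight $0$ is impossible, since $X$ would have rank one on $D$, while elements of $\mathfrak c$ have even rank.

For weight $-2$ we have $x=(1,0,1,0)$, and $Q$ corresponds to a Lagrangian $\Lambda$ with $f(\wedge^3\Lambda)=0$. The group $U\cap Q$ maps onto the Siegel unipotent radical of $M=GSp_6$. The element $f_Q\in\operatorname{Sym}^2\Lambda$ is the derivative of $f$ at $\Lambda$ along the Lagrangian Grassmannian. Put $i=\dim\Lambda\cap D'$ and $j=\dim\Lambda\cap D''$. These are both zero or both positive.

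If $i=j=0$, then $\Lambda$ is the graph of an invertible symmetric matrix. The derivative of the determinant there has rank three, so (V1) applies.

If $i+j=3$, then $L$ is a maximal parabolic subgroup of $C$. Its unipotent radical acts trivially on $\Lambda$, so (V2) applies.

If $i=j=1$, then in suitable dual bases $\Lambda=\langle v_1,v_3^*,v_2+cv_2^*\rangle$ with $c\neq0$, and $f_Q=\pm cv_1^2\pm(v_3^*)^2$. Put $\Lambda_2=\langle v_1,v_3^*\rangle$. The unipotent radical of $L$ is $N_C$, and its image in $GL(\Lambda)$ is $1+\operatorname{Hom}(\Lambda/\Lambda_2,\Lambda_2)$. Expand $\Psi_Q$ along this image. The terms are attached to Whittaker pairs $(S,f_Q+y)$ with $S=\operatorname{diag}(3,1,1,-1,-1,-3)$.

Here $f_Q$ maps the weight $1$ plane isomorphically onto the weight $-1$ plane, and a nonzero $y$ is nonzero on the latter. Thus $(f_Q+y)^2\neq0$ for $y\ne0$, and these terms vanish by Lemma 1(a). So $\Psi_Q$ is $N_C(\mathbb A)$-invariant, and (V2) applies. This completes the proof of Theorem 8. ∎

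## 6. An example with a theta function

In all the exceptions so far the open term vanishes. One might therefore hope to save the conjecture by assuming that it does not.

**Theorem 9.** *Let $H=F_4$, $\mathcal O=\widetilde A_2+A_1$ and $P=P_3$, and let $\tau$ be trivial. Then $C=SL_2$, equation (2) holds, and (1) is of open orbit type. There is a cuspidal $\pi$ for which the open term and a non-open term are both nonzero.*

### 6.1. A lemma on binary cubic forms

Let $\Sigma$ be the space of binary cubic forms, with an $SL_2$-invariant symplectic form. Its Dynkin index is $10$, which is even, so the metaplectic cover splits over $SL_2(\mathbb A)$. Let $\omega$ be the Weil representation and $\theta^\Sigma_\phi$ the associated theta series. Put $n(r)=\exp(rX)=\left(\begin{smallmatrix}1&r\\&1\end{smallmatrix}\right)$.

**Lemma 10.** *For every $a\in F^\times$ there is an irreducible cuspidal representation $\pi$ of $SL_2(\mathbb A)$ on which neither of the following integrals vanishes:*
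$$\int_{[SL_2]}\varphi_\pi(g)\theta^\Sigma_\phi(g)\,dg,\qquad\int_{F\backslash\mathbb A}\varphi_\pi(n(r))\psi(ar)\,dr.$$

*Proof.* We construct a cuspidal $\theta^\Sigma_\phi$ with a suitable Whittaker coefficient. The cubic form $w=\xi x^3+3\eta x^2y+3\zeta xy^2+dy^3$ has Hessian
$$(\xi\zeta-\eta^2)x^2+(\xi d-\eta\zeta)xy+(\eta d-\zeta^2)y^2.$$
Its first coefficient $m(w)$ is a nonzero constant multiple of $\langle Xw,w\rangle$. Realize $\omega$ on functions of $(\xi,\eta)$. Then $n(r)$ acts by translating $\eta$ by $\pm r\xi$ and multiplying by $\psi$ of a polynomial.

Let $v\nmid6$ be a finite place at which all the data are unramified and $a$ is a unit. Let $\varpi\in F$ be a uniformizer at $v$, and let $\phi_0$ be the characteristic function of $\mathfrak o_v^2$. It is fixed by $SL_2(\mathfrak o_v)$ and by the Heisenberg operators of $\Sigma(\mathfrak o_v)$. For $w\in\Sigma(\mathfrak o_v)$ put $\phi_w=\omega(\varpi^{-1}w)\phi_0$. The Heisenberg commutation relation gives
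$$\omega(k)\phi_w=\phi_{kw},\qquad\omega(n(r))\phi_w=\psi_v\big(c\,m(w)\varpi^{-2}r\big)\phi_w \tag{7}$$
for $k\in SL_2(\mathfrak o_v)$ and $r\in\varpi\mathfrak o_v$. The constant $c\in F^\times$ is independent of $v$, so we may assume it is a unit.

Take $\xi=1$, $\eta=0$ and $\zeta=a/c$, and choose $d$ so that $d^2+4\zeta^3$ is a nonsquare modulo $\varpi$. This is possible because the number of squares in the residue field is prime to the characteristic, so no nonzero translation preserves them. The Hessian of $w$ is now anisotropic modulo $\varpi$. Hence $m(kw)$ is a unit for every $k$.

By (7), $n(\varpi\mathfrak o_v)$ acts on each $\omega(k)\phi_w$ by a nontrivial character. The Iwasawa decomposition at $v$ then shows that $\theta^\Sigma_\phi$ is cuspidal on $SL_2$ whenever $\phi_v=\phi_w$.

The support of $\phi_w$ is $(\xi_0,0)+\mathfrak o_v^2$, with $\xi_0=\pm\varpi^{-1}$. At a large finite set of other places, including the infinite ones, take nonnegative bump functions concentrated near $(\xi_0,0)$. Elsewhere take the unramified vector. If the supports are small enough, only $\xi=\xi_0$ contributes to $\theta_\phi^\Sigma(n(r))$. Collapsing the sum over $\eta$ gives
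$$\int_{F\backslash\mathbb A}\theta^\Sigma_\phi(n(r))\psi(-a\varpi^{-2}r)\,dr=\int_{\mathbb A}\omega(n(r))\phi(\xi_0,0)\,\psi(-a\varpi^{-2}r)\,dr.$$
The right side is a product of local integrals, almost all equal to $1$. Those with bump functions are nonzero. At $v$ the integrand is supported on $\varpi\mathfrak o_v$, where it is a nonzero constant by (7).

Thus $\theta^\Sigma_\phi$ has a nonzero Whittaker coefficient for $a\varpi^{-2}$. It is cuspidal of uniform moderate growth, hence square integrable. Some irreducible summand onto which it projects nontrivially must also have this coefficient. That summand then has the coefficient for $a$, since the ratio is a square. Take $\pi$ to be its complex conjugate. ∎

### 6.2. Proof of Theorem 9

The diagram of $\mathcal O$ is $0101$, so $h=(4,1,1,0)$. Equation (2) reads $0+20=18+2$. Let $A$ and $B$ be the standard representations of $SL_2^{\alpha_1}$ and $SL_2^{\alpha_3}$. Then
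$$\mathfrak h_1=(A\otimes\operatorname{Sym}^2B)\oplus B,\qquad\mathfrak h_2=F\oplus(A\otimes B).$$
The roots of the four summands are, in order,
$$\epsilon_i+k\epsilon_4\ \ (i=2,3;\ k=0,\pm1),\qquad\tfrac12(1,-1,-1,\pm1),\qquad\epsilon_2+\epsilon_3,\qquad\tfrac12(1,\pm(1,-1),\pm1).$$
The form $f$ is nonzero on $F$ and nondegenerate on $A\otimes B$. It identifies $A$ with $B$, and $C$ is the diagonal $SL_2$.

Under $C$ we have $\mathfrak h_1=\Sigma\oplus B'\oplus B$, where $A\otimes\operatorname{Sym}^2B=\Sigma\oplus B'$ and $B'\cong B$. The Dynkin index is $12$, so the cover again splits. By Schur's lemma, $\Sigma$ is orthogonal to $B'\oplus B$. The summand $B$ is isotropic, since the sum of its two roots is not a root. Hence it is perfectly paired with $B'$.

By (V1), a term vanishes unless $f$ kills all $x$-weights $\le0$. With $x_2\ge x_3$ and $x_4\ge0$, this requires
$$x_2+x_3>0,\qquad x_1>|x_2-x_3-x_4|.$$
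There are three solutions, and each gives one $C(F)$-orbit. We put $\mathfrak i=\mathfrak h_1\cap\mathfrak q$ and let $b$ be a lowest weight vector of $B$.

| | $x$ | Orbit | $L$ | $\mathfrak i$ |
|---|---|---|---|---|
| $Q_0$ | $(3,1,1,1)$ | the main component $\mathbb P(B)$ | $B_C$ | $(A\otimes b^2)\oplus Fb$ |
| $Q_1$ | $(2,2,2,0)$ | a point | $C$ | $B$ |
| $Q_2$ | $(2,2,0,2)$ | the diagonal of $\mathbb P(A)\times\mathbb P(B)$ | $B_C$ | four-dimensional |

The first row shows that the integral is of open orbit type.

In each row $f\in\mathfrak u_Q$, so $\mathfrak i$ is isotropic. Since $\tau$ is trivial, $\Phi_Q$ is invariant under $(U\cap Q)(\mathbb A)$ and transforms under $L(\mathbb A)$ by a character. Integrating $\theta$ over $[U\cap Q]$ gives, on $L(\mathbb A)$, a theta function for $\mathfrak i^\perp/\mathfrak i$, times a factor depending on the determinant on $\mathfrak i$. Every theta function for $\mathfrak i^\perp/\mathfrak i$ arises in this way [GH, §8.2].

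For $Q_2$ the space $\mathfrak i$ is Lagrangian. The inner period factors through the constant term of $\varphi_\pi$, so it vanishes.

For $Q_1$ we have $\mathfrak i^\perp/\mathfrak i\cong\Sigma$. Therefore
$$\Pi_{Q_1}(1)=\Phi_{Q_1}(1)\int_{[SL_2]}\varphi_\pi(g)\theta^\Sigma_\phi(g)\,dg. \tag{8}$$

For $Q_0$, the torus of $C$ has weights $-3,-1,-1$ on $\mathfrak i$, and hence weights $\pm1$ on $\mathfrak i^\perp/\mathfrak i$. Let $w=w_\Sigma+w_{B'}+w_B$ be a nonzero vector of weight $1$ in $\mathfrak i^\perp$. Orthogonality to $b$ gives $w_{B'}=0$. The weight $-1$ vector of $A\otimes b^2$ is not a symmetric tensor, so it has a nonzero component in $B'$. Orthogonality to this vector forces $w_\Sigma\ne0$. If $Y\in\mathfrak c$ is the lowering operator, it follows that
$$\langle Yw,w\rangle=\langle Yw_\Sigma,w_\Sigma\rangle\ne0.$$
So the unipotent radical of $L$ acts nontrivially on the plane $\mathfrak i^\perp/\mathfrak i$.

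Identify $L$ with the upper triangular subgroup of $SL_2$, and write $t$ for $\operatorname{diag}(t,t^{-1})$. The theta function of this plane at $n(r)t$ is, up to a factor depending only on $t$,
$$\sum_{\eta\in F}\psi(a\eta^2r)\phi'(t\eta).$$
Here $a\in F^\times$ is fixed and $\phi'\in\mathcal S(\mathbb A)$ is arbitrary. The term $\eta=0$ contributes zero by cuspidality. The others unfold to
$$\Pi_{Q_0}(1)=\Phi_{Q_0}(1)\int_{\mathbb A^\times}\Big(\int_{F\backslash\mathbb A}\varphi_\pi(n(r)t)\psi(ar)\,dr\Big)\phi'(t)\mu_s(t)\,d^\times t. \tag{9}$$
As in Lemma 5, the character $\mu_s$ has absolute value a large positive power of $|t|$. So (9) converges absolutely, by comparison with Tate's integral.

Choose $\pi$ by Lemma 10 for this $a$. Then (8) is nonzero for suitable data. So is (9), because the inner integral is not identically zero and $\phi'$ is arbitrary. Both inner periods are continuous on $J(\mathbb A)$. By Lemma 2, neither $I_{Q_0}$ nor $I_{Q_1}$ vanishes. ∎
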